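\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Instability of a driven system with shrinking gaps,\\
Complete ionization of the hydrogen atom}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the hydrogen atom in a homogeneous, time periodic electric
field of zero mean, for instance monochromatic light of any polarization in
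the dipole approximation. We prove that for almost every amplitude and
frequency the Floquet operator has purely absolutely continuous spectrum,
so that every initial state is completely ionized. The field need not be
weak and the frequency need not be high. The proof continues a hypothetical
family of bound states to zero field at fixed quasi-energy, where it would
force a multiphoton ionization amplitude to vanish identically. We show
that no such amplitude does.
\end{abstract}

\section{Introduction}

We ask whether an electron can stay bound to a proton under the action of a
time periodic electric field of arbitrary strength. The dynamics is
generated by
\begin{equation}\label{H}
H(t)=-\Delta-\frac1{|x|}+\lambda\,\cE(\omega t)\cdot x
\qquad\hbox{on }L^2(\bR^3).
\end{equation}
The profile $\cE:\bR\to\bR^3$ is continuous, $2\pi$ periodic, of zero mean
and not identically zero. The parameters are the amplitude $\lambda\in\bR$
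and the frequency $\omega>0$. The main example is $\cE(t)=(0,0,\cos t)$.

The stability of a periodically driven system is decided by its Floquet
operator, the evolution over one period. Its eigenvectors span the states
with precompact trajectories, whereas the states in its continuous subspace
escape \cite{EV,YK}. Our starting point is the paper of Asch, Duclos and
Exner \cite{ADE}. They proved stability, in a perturbative regime, for an
electrically driven system whose gaps grow with the energy. They also
discussed the picture of Ao \cite{Ao} for periodic structures, in which
growing gaps lead to point spectrum and shrinking gaps to continuous
spectrum. See \cite{Ho3} for abstract systems with growing gaps and
\cite{FL} for the borderline case of constant gaps. The hydrogen atom is
the basic physical system at the opposite end from \cite{ADE}: its gaps
shrink like $n^{-3}$ and its levels end in a continuum. One expects that no
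state at all survives the driving. This is called complete ionization.

The problem has a long history. Yajima \cite{Ya2}, Graffi and Yajima
\cite{GY} and Howland \cite{Ho2} developed complex scaling for AC Stark
Hamiltonians. A given level turns into a resonance in a weak field, and the
leading term of its width is the square of a multiphoton amplitude. This
theory needs a smallness condition which depends on the level, so it does
not exclude eigenvalues for any given $\lambda\ne0$. M{\o}ller and Skibsted
\cite{MS} proved for all field strengths that singular continuous spectrum
is absent and that non-threshold eigenfunctions, if there are any, decay
exponentially. For strong fields the physics literature predicts
``stabilization'', that is, lifetimes which grow with the intensity
\cite{Ga}.

Complete ionization at arbitrary strength was proved by Costin, Lebowitz
and their collaborators for several models: a one dimensional $\delta$ well
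of oscillating depth \cite{CCLR}, a one dimensional $\delta$ well with
dipole coupling \cite{CLS}, and the Coulomb problem with $\cE\cdot x$
replaced by a compactly supported radial forcing \cite{CLT}. These are the
closest earlier results. For (\ref{H}) itself, absence of eigenvalues has
to our knowledge not been established for any $\lambda$ and $\omega$.

We prove that \emph{for every profile $\cE$ and Lebesgue almost every
$(\lambda,\omega)\in\bR\times(0,\infty)$ the Floquet operator of
(\ref{H}) has purely absolutely continuous spectrum}. Every wave packet
then tends weakly to zero and leaves every bounded region. We do not prove
that the exceptional set consists of the line $\lambda=0$ alone. In the
model of \cite{CCLR}, exceptional forcings with bound states do exist.

The argument is global in the parameters. If eigenvalues existed on a set
of positive measure they would form an analytic family. One would like to
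follow this family down to zero field, but on the way it could disappear at
a threshold. We therefore keep the quasi-energy fixed and let the nuclear
charge vary instead; by scaling, this is a change of the frequency. A sign
property of the Birman--Schwinger operator prevents the branch from ending
or turning back. A virial estimate prevents the charge from escaping to
infinity. So the branch reaches zero field, where its existence means that
an $N$ photon ionization amplitude of a hydrogen level vanishes. We finally
show, for every level and every $N$, that this happens for countably many
photon energies only.

In section \ref{dilated} we fix notations and recall, with proofs, the
complex scaling of the problem. Section \ref{nonthreshold} contains the
main argument; its result is Theorem \ref{curves}. Eigenvalues at the
thresholds are treated in section \ref{threshold}, and complete ionization
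is Corollary \ref{ionization}.

\section{The problem and its Dilated Representation}\label{dilated}

{\bf Notations}. We write $r=|x|$, $p=-i\nabla$, $D_t=-i\partial_t$,
$\bT=\bR/2\pi\bZ$ and
\[
\cK=L^2(\bT;L^2(\bR^3)),\qquad
\cD=H^1(\bT;L^2(\bR^3))\cap L^2(\bT;H^2(\bR^3)),
\]
with $\|f\|_\cD=\|f\|+\|D_tf\|+\|p^2f\|$. Scalar products are linear in the
second argument. Finite sets are called countable. Constants $C$ may change
from line to line. We denote by $A$ the primitive of $-2\cE$ with zero mean
and by $B$ a primitive of $A$; both are $2\pi$ periodic.

Put $a(t)=\lambda A(\omega t)/2\omega$. We substitute
$\psi=\exp(ia(t)\cdot x-i\int_0^t|a|^2)\varphi$ in the Schr\"odinger
equation, and measure time in units of $\omega^{-1}$ and length in units of
$\omega^{-1/2}$. The Hamiltonian becomes
\begin{equation}\label{h}
h(t)=p^2+\alpha A(t)\cdot p-\frac Zr,\qquad
\alpha=\lambda\omega^{-3/2},\quad Z=\omega^{-1/2}.
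\end{equation}
The map $(\lambda,\omega)\mapsto(\alpha,Z)$ is a diffeomorphism of
$\bR\times(0,\infty)$. The operator $h(t)$ has the constant domain $H^2$
and is $C^1$ in $t$, so it has a unitary propagator $U(t,s)$ which
preserves $H^2$. As usual, the evolution $\cU(t)$ of (\ref{H}) is defined
by undoing the substitution. The Floquet operator $\cU(2\pi/\omega)$ is, up
to a constant phase, unitarily equivalent to $U(2\pi,0)$.

The Floquet Hamiltonian $K=K(\alpha,Z)$ is the self-adjoint operator in
$\cK$ defined by $(e^{-isK}f)(t)=U(t,t-s)f(t-s)$, see \cite{Ho1,Ya1}. This
group preserves $C^1(\bT;L^2)\cap C(\bT;H^2)$. Hence $\cD$ is a core, on
which
\[
K=D_t+h(t).
\]
Moreover $e^{-2\pi iK}$ is unitarily equivalent to $1\otimes U(2\pi,0)$,
and $K$ is unitarily equivalent to $K+1$. It is therefore enough to study
quasi-energies $\epsilon\in[0,1)$. The integers are the thresholds.

Let $(S_sf)(t,x)=e^{3s/2}f(t,e^sx)$ be the dilation group. We write
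$S_s=e^{isG}$ and define $S_\theta=e^{i\theta G}$ for complex $\theta$ by
the spectral theorem. On $\cD$ we put
\[
K^0_\theta=D_t+e^{-2\theta}p^2+e^{-\theta}\alpha A\cdot p,\qquad
K_\theta=K^0_\theta-e^{-\theta}\frac Zr ,
\]
so that $K_s=S_sKS_{-s}$ for real $s$. Finally let
$\Sigma_\theta=\bZ+e^{-2\theta}[0,\infty)$ and
\[
\|\psi\|_*=\|S_{i\pi/8}\psi\|_\cD+\|S_{-i\pi/8}\psi\|_\cD .
\]
The next theorem is the Aguilar--Combes theory \cite{AC} for this model,
compare \cite{Ho2,GY}, with $Z$ treated as a spectral parameter.

\begin{theorem}\label{scaling}
Let $0<|\im\theta|<\pi/4$ and $\epsilon\in\bR\setminus\bZ$.
\begin{enumerate}
\item[(i)] For $z\notin\Sigma_\theta$ and $\alpha\in\bC$ the map
$K^0_\theta-z:\cD\to\cK$ is bijective. The operator
\[
M_\theta(z,\alpha)=e^{-\theta}r^{-1}(K^0_\theta-z)^{-1}
\]
is compact in $\cK$ and holomorphic in $(\theta,z,\alpha)$.
\item[(ii)] If $\im\theta>0$ and $\alpha\in\bR$, every eigenvalue $\mu$ of
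$M_\theta(\epsilon,\alpha)$ satisfies $\im\mu\ge0$.
\item[(iii)] For $\alpha\in\bR$, $Z>0$ the operator $K$ has no singular
continuous spectrum, and $S_\theta$ maps $\ker(K-\epsilon)$ bijectively
onto $\ker(K_\theta-\epsilon)$. In particular $\epsilon$ is an eigenvalue
of $K$ if and only if $1/Z$ is an eigenvalue of
$M_\theta(\epsilon,\alpha)$.
\item[(iv)] One has $\|\psi\|_\cD\le C\|\psi\|_*$, so
$\ker(K-\epsilon)\subset\cD$. Suppose that
$(\alpha_j,Z_j)\to(\alpha,Z)$ in $\bR\times(0,\infty)$, and that
$K(\alpha_j,Z_j)\psi_j=\epsilon\psi_j$ with $\|\psi_j\|_*=1$. Then a
subsequence of $\psi_j$ converges in $\cD$ to a nonzero element of
$\ker(K(\alpha,Z)-\epsilon)$.
\end{enumerate}
\end{theorem}

{\bf Proof.} In (i) and (iii) we take $\im\theta>0$. For the other sign one
exchanges the upper and lower half planes.

(i) After Fourier transformation in $x$ the operator $K^0_\theta-z$ acts in
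$L^2(\bT)$ for each fixed $p$. Conjugation by
$\exp(ie^{-\theta}\alpha B(t)\cdot p)$ turns it into
$D_t+e^{-2\theta}p^2-z$. It is thus invertible, locally uniformly in $p$.
For large $|p|$ and all $k\in\bZ$ we have
$|k+e^{-2\theta}p^2-z|\ge c(|k|+p^2)$ with $c>0$, and the term of first
order in $p$ is absorbed by a Neumann series. This proves bijectivity, and
holomorphy follows.

The operator $r^{-1}(1+|D_t|+p^2)^{-1}$ is the direct sum of the compact
operators $r^{-1}(1+|k|+p^2)^{-1}$, whose norms tend to zero by Hardy's
inequality. So $r^{-1}:\cD\to\cK$ is compact, and so is $M_\theta$. We note
that
\[
K_\theta-z=(1-ZM_\theta(z,\alpha))(K^0_\theta-z):\cD\to\cK
\]
is Fredholm of index zero.

(ii) Let $\alpha\in\bR$, $\im Z\ge0$ and $0<\beta<\pi/4$. Using
$\langle f,r^{-1}f\rangle\le2\|f\|\,\|pf\|$ we find for $f\in\cD$
\begin{align}
\im\langle f,K_{i\beta}f\rangle
&=-\sin2\beta\,\|pf\|^2-\alpha\sin\beta\,\langle f,A\cdot pf\rangle
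\nonumber\\
&\quad+(\re Z\sin\beta-\im Z\cos\beta)\langle f,r^{-1}f\rangle
\ \le\ C\beta\|f\|^2,\label{range}
\end{align}
with $C$ independent of $\beta$. Fix $z$ with $\im z>0$. By (\ref{range}),
$1-ZM_{i\beta}(z,\alpha)$ is invertible for small $\beta$. By the analytic
Fredholm theorem, the set of $\theta$ in the upper strip for which
$1-ZM_\theta$ is not invertible is discrete. This set is invariant under
real translations, because $M_{\theta+s}=S_sM_\theta S_{-s}$. Hence it is
empty. In particular $M_\theta(z,\alpha)$ has no eigenvalue with
$\im\mu<0$. Nonzero eigenvalues of compact operators are stable under small
perturbations, so the same holds for $z=\epsilon$.

(iii) Let $\cK_c$ be the set of vectors with compact spectral support with
respect to $G$. For $f,g\in\cK_c$ and $\im z>0$ we claim that
\begin{equation}\label{abc}
\langle f,(K-z)^{-1}g\rangle
=\langle S_{\bar\theta}f,(K_\theta-z)^{-1}S_\theta g\rangle .
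\end{equation}
The right side is holomorphic in $\theta$ and invariant under real
translations, hence constant. By (\ref{range}) the operators
$(K_{i\beta}-z)^{-1}$ are uniformly bounded as $\beta\downarrow0$. Since
$K_{i\beta}\to K$ on the core $\cD$, they converge strongly to
$(K-z)^{-1}$. This proves (\ref{abc}).

The right side of (\ref{abc}) is meromorphic in $z$ on the connected set
$\bC\setminus\Sigma_\theta$, which contains $\bR\setminus\bZ$. The singular
parts of the spectral measures therefore live on a countable set, and there
is no singular continuous spectrum.

The left side is $O(1/\im z)$ and $\cK_c$ is dense, so
$(K_\theta-z)^{-1}$ has at most a simple pole at $\epsilon$. Its Riesz
projection $\Pi_\theta$ thus has the finite dimensional range
$\ker(K_\theta-\epsilon)$. If $\Pi$ is the orthogonal projection on
$\ker(K-\epsilon)$, taking residues gives
$\langle f,\Pi g\rangle=
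\langle S_{\bar\theta}f,\Pi_\theta S_\theta g\rangle$. The set $\cK_c$ is
a core for each of the operators $S_\zeta$, $\zeta\in\bC$, and they map it
onto itself. It follows that $\Pi g\in D(S_\theta)$ and
$S_\theta\Pi g=\Pi_\theta S_\theta g$. So the injective operator $S_\theta$
maps $\Pi\cK_c$ onto the range of $\Pi_\theta$. Being finite dimensional,
$\Pi\cK_c$ is the whole range of $\Pi$.

(iv) Let $\beta=\pi/8$. By the spectral theorem
\[
\psi=(2\cosh\beta G)^{-1}(S_{i\beta}\psi+S_{-i\beta}\psi),\qquad
(2\cosh\beta G)^{-1}=\int_\bR\frac{S_s\,ds}{4\beta\cosh 4s}.
\]
The norm of $S_s$ in $\cD$ is at most $e^{2|s|}$, so the integral is
bounded in $\cD$. This gives the inequality. For $\theta=\pm i\beta$ we
have
\[
S_\theta\psi_j=Z_je^{-\theta}(K^0_\theta(\alpha_j)-\epsilon)^{-1}
r^{-1}S_\theta\psi_j .
\]
By compactness of $r^{-1}:\cD\to\cK$, both sequences
$S_{\pm i\beta}\psi_j$ converge in $\cD$ along a subsequence. Then $\psi_j$
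converges in $\cD$. The limit solves the eigenvalue equation, and
$\|\psi\|_*=1$ because the operators $S_{\pm i\beta}$ are closed.
\eop

From now on $M=M_{i\pi/8}$.

\section{Instability away from the thresholds}\label{nonthreshold}

In this section we study the set
\[
\cB=\{(\epsilon,\alpha,Z)\in(0,1)\times\bR\times(0,\infty);\
\epsilon\hbox{ is an eigenvalue of }K(\alpha,Z)\}
\]
and its sections
$\cB_\epsilon=\{(\alpha,Z);\ (\epsilon,\alpha,Z)\in\cB\}$.

\begin{theorem}\label{curves}
\begin{enumerate}
\item[(i)] There is a countable set $\cN\subset(0,1)$ such that
$\cB_\epsilon$ is countable for every $\epsilon\in(0,1)\setminus\cN$.
\item[(ii)] $\cB$ is a countable union of points and of connected real
analytic curves.
\end{enumerate}
\end{theorem}

{\bf Proof.} Fix $\epsilon\in(0,1)$. By a \emph{branch} we mean a real
analytic function $Z:I\to(0,\infty)$ on an open interval whose graph lies
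in $\cB_\epsilon$. We first show that every branch extends to $\bR$. The
following virial estimate controls its slope. Vector fields which are
modified near the nucleus were used for the Mourre estimate in \cite{MS}.

\begin{lemma}\label{virial}
For every $\alpha_0>0$ there is a constant $C$ such that
\[
|\langle\psi,A\cdot p\,\psi\rangle|
\le C(1+Z)\langle\psi,r^{-1}\psi\rangle
\]
whenever $|\alpha|\le\alpha_0$, $Z>0$ and $\psi\in\cD$ is an eigenvector of
$K(\alpha,Z)$.
\end{lemma}

{\bf Proof.} (Of the Lemma) Write $X=\|p\psi\|^2$,
$J=\langle\psi,A\cdot p\psi\rangle$ and
$m=\langle\psi,r^{-1}\psi\rangle$. The vector $S_s\psi$ is an eigenvector
of $K_s$ with the same eigenvalue, so
$\langle S_s\psi,(K_s-K)\psi\rangle=0$. Dividing by $s$ and letting
$s\to0$ gives
\begin{equation}\label{vir1}
2X+\alpha J=Zm .
\end{equation}

Let $\xi(x)=\xi_0(|x|/R)$ with $R\ge1$, where $\xi_0$ is smooth, vanishes
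on $[0,1]$ and equals $1$ on $[2,\infty)$. Put $F(t,x)=\xi(x)B(t)$ and
$\Lambda=\frac12(F\cdot p+p\cdot F)$. Integration by parts shows, first for
smooth functions and then by continuity for all $f\in\cD$, that
\begin{align*}
-2\im\langle Kf,\Lambda f\rangle
&=\re\langle f,\xi A\cdot pf\rangle
+2\re\sum_{j,k}\langle p_jf,(\partial_jF_k)p_kf\rangle\\
&\quad-\tfrac12\langle f,(\Delta\operatorname{div}F)f\rangle
+\alpha\re\langle f,(A\cdot\nabla\xi)B\cdot pf\rangle\\
&\quad-Z\langle f,r^{-3}(F\cdot x)f\rangle .
\end{align*}
For $f=\psi$ the left side vanishes.

Let $\chi$ be the indicator function of $\{r\le2R\}$, so that
$\|\chi\psi\|^2\le2Rm$. The first term on the right differs from $J$ by at
most $C\|\chi\psi\|\sqrt X$. The other four terms are bounded by $C_1X/R$,
$C\|\chi\psi\|^2$, $C\alpha_0\|\chi\psi\|\sqrt X$ and $CZm$ respectively,
where $C_1$ depends on $B$ and $\xi_0$ only. Therefore
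\[
|J|\le\frac{2C_1}RX+C(R,\alpha_0)(1+Z)m .
\]
By (\ref{vir1}), $2X\le Zm+\alpha_0|J|$. The assertion follows if we choose
$R\ge2C_1\alpha_0$.
\eop

\begin{lemma}\label{global}
Every branch extends to a branch defined on all of $\bR$.
\end{lemma}

{\bf Proof.} (Of the Lemma) Let $I$ be the maximal interval of a branch.
Take $\alpha\in I$ and $\alpha_j\to\alpha$ with $\alpha_j\neq\alpha$. By
Theorem \ref{scaling}(iv) we may assume that eigenvectors $\psi_j$ at
$(\alpha_j,Z(\alpha_j))$ converge in $\cD$ to an eigenvector $\psi$ at
$(\alpha,Z(\alpha))$. All of them have the eigenvalue $\epsilon$, so
\[
(Z(\alpha_j)-Z(\alpha))\langle\psi,r^{-1}\psi_j\rangle
=(\alpha_j-\alpha)\langle\psi,A\cdot p\,\psi_j\rangle .
\]
Lemma \ref{virial} now gives $|Z'|\le C(1+Z)$ on bounded subsets of $I$.

Suppose that $I$ has a finite endpoint $\alpha_*$. Since $\log(1+Z)$ is
Lipschitz near $\alpha_*$, the branch has a finite limit $Z_*$ there. We
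have $Z_*>0$ because $1/Z(\alpha)\le\|M(\epsilon,\alpha)\|$. Thus $1/Z_*$
is a nonzero eigenvalue of the compact operator $M(\epsilon,\alpha_*)$.

For complex $\alpha$ near $\alpha_*$, the eigenvalues of
$M(\epsilon,\alpha)$ near $1/Z_*$ are the values of finitely many
convergent Puiseux series \cite[II.1.2 and VII.1.3]{Ka}. The analytic
function $1/Z(\alpha)$ coincides with one of their determinations. So there
are an integer $q\ge1$, a sign, and a function $\phi(s)=\sum_jc_js^j$
holomorphic at $0$, with two properties. First, $\phi(s)$ is an eigenvalue
of $M(\epsilon,\alpha_*\pm s^q)$ for all small complex $s$. Second,
$\phi(s)=1/Z(\alpha_*\pm s^q)$ for small $s>0$. In particular the $c_j$ are
real.

For small $\rho>0$ the numbers $\phi(\rho e^{i\pi/q})$ and
$\phi(\rho e^{-i\pi/q})$ are complex conjugate eigenvalues of $M$ at the
real parameter $\alpha_*\mp\rho^q$. By Theorem \ref{scaling}(ii) they must
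be real. Hence $c_j\sin(\pi j/q)=0$ for all $j$, and $\phi$ is a real power
series in $s^q$. By Theorem \ref{scaling}(iii) this continues the branch
beyond $\alpha_*$, a contradiction.
\eop

The next lemma concerns the atom without field. It says that the $N$ photon
ionization amplitude of lowest order does not vanish. Laplace transforms of
such chains of equations have been used to compute these amplitudes
\cite{Ze,GT}. Here we continue them to large negative photon energies,
where they have a sign.

\begin{lemma}\label{chain}
Let $H_C=-\Delta-2/r$ and let $n,N\ge1$ be integers. There is a countable
set $\cZ_{n,N}$ with the following property. Let
$\nu\in(0,\infty)\setminus\cZ_{n,N}$ and $E_j=-n^{-2}+j\nu$. Assume that
$E_{N-1}<0<E_N$ and that none of $E_1,\dots,E_{N-1}$ is an eigenvalue of
$H_C$. If $e\in\bC^3\setminus\{0\}$ and $u_0,\dots,u_N\in H^2(\bR^3)$
satisfy
\begin{equation}\label{uchain}
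(H_C-E_0)u_0=0,\qquad (H_C-E_j)u_j=e\cdot\nabla u_{j-1}\quad(1\le j\le N),
\end{equation}
then $u_0=0$.
\end{lemma}

{\bf Proof.} (Of the Lemma) Assume that $u_0\ne0$. We show that $\nu$ is a
zero of one of $n$ nontrivial analytic functions which depend on $n$ and
$N$ only.

\emph{Reduction to a radial chain.} Let $\ell<n$ be the highest angular
momentum present in $u_0$. The corresponding component is $f_0(r)Y_0(x)$.
Here $Y_0\ne0$ is a homogeneous harmonic polynomial of degree $\ell$, and
$f_0$ is $e^{-r/n}$ times a polynomial, normalized by $f_0(0)=1$. The
radial equation at $r=0$ gives $f_0'(0)=-1/(\ell+1)$. Thus
\begin{equation}\label{cusp}
f_0'(r)=q(r)e^{-r/n},\qquad q(0)\ne0,
\end{equation}
with a polynomial $q$ that depends on $n$ and $\ell$ only.

If $Y\neq0$ is harmonic and homogeneous of degree $l$, then
$(e\cdot x)Y=Y^++r^2Y^-$ with $Y^\pm$ harmonic of degree $l\pm1$. We have
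$Y^+\ne0$. Indeed $r^2$ is irreducible in $\bC[x_1,x_2,x_3]$, and it
divides neither $e\cdot x$ nor a nonzero harmonic polynomial. The function
$e\cdot\nabla(f(r)Y)$ contains the angular momenta $l\pm1$ only, and its
component $l+1$ is $r^{-1}f'Y^+$.

Put $Y_j=Y_{j-1}^+$ and $L_j=\ell+j$. For $j\ge1$ the operator $H_C-E_j$ is
injective and rotation invariant. By induction the highest angular momentum
in $u_j$ is at most $L_j$, and this component has the form $f_j(r)Y_j(x)$.
The functions $g_j=r^{L_j+1}f_j$ belong to the domains of the partial wave
operators in $L^2(0,\infty)$,
\[
H_j=-\frac{d^2}{dr^2}+\frac{L_j(L_j+1)}{r^2}-\frac2r ,
\]
and they satisfy
\[
(H_j-E_j)g_j=P_jg_{j-1},\qquad P_j=\frac d{dr}-\frac{L_j}r
\qquad(1\le j\le N).
\]

\emph{The adjoint chain.} For $1\le j<N$ the number $E_j$ is in the
resolvent set of $H_j$. For small $|\delta|$ it is therefore in the
resolvent set of
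$e^{\delta r}H_je^{-\delta r}=H_j+2\delta\,d/dr-\delta^2$. Consequently
$e^{\delta r}g_j\in D(H_j)$ for $j<N$ and small $\delta>0$.

Let $v_N\ne0$ be the solution of $(H_N-E_N)v_N=0$ which is regular at the
origin. Since $E_N>0$, both $v_N$ and $v_N'$ are bounded. With
$P_j^*=-d/dr-L_j/r$ we define successively, in the spaces
$e^{\delta r}D(H_j)$,
\[
v_j=(H_j-E_j)^{-1}P_{j+1}^*v_{j+1},\qquad j=N-1,\dots,1 .
\]
As $g_N$ and $g_N'$ are square integrable, the Wronskian of $v_N$ and $g_N$
tends to zero along a sequence $r\to\infty$. It also vanishes at the
origin. Hence $\int v_NP_Ng_{N-1}\,dr=0$. For $1\le j<N$, integration by
parts gives
\[
\int v_{j+1}P_{j+1}g_j\,dr=\int\big((H_j-E_j)v_j\big)g_j\,dr
=\int v_jP_jg_{j-1}\,dr .
\]
Therefore $\int v_1P_1g_0\,dr=\int r^{L_1}v_1f_0'\,dr=0$.

The Laplace transforms
$\Psi_j(\sigma)=\int_0^\infty e^{-\sigma r}r^{L_j}v_j\,dr$ are holomorphic
for $\re\sigma>\delta$, and we may take $\delta^2<|E_{N-1}|$. By
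(\ref{cusp}) we have shown that
\begin{equation}\label{vanish}
\big(q(-\partial_\sigma)\Psi_1\big)(1/n)=0 .
\end{equation}
In terms of $w_j=r^{L_j}v_j$ and $w_{N+1}=0$, the equation for $v_j$ reads
\[
-rw_j''+2L_jw_j'-2w_j-E_jrw_j=-w_{j+1}' .
\]
Since $w_j(0)=0$ we obtain, with $\Psi_{N+1}=0$,
\begin{equation}\label{sigma}
(\sigma^2-n^{-2}+j\nu)\Psi_j'+2\big((L_j+1)\sigma-1\big)\Psi_j
=-\sigma\Psi_{j+1}.
\end{equation}
For $j=N$ this equation is homogeneous and regular at $\sigma=1/n$. So
$\Psi_N(1/n)\ne0$, and we normalize $v_N$ by $\Psi_N(1/n)=1$. Now put
\[
\sigma=\sigma(y)=(n^{-2}-\nu y)^{1/2},\qquad\Phi_j(y)=\Psi_j(\sigma(y)).
\]
The functions $\Phi_j$ are holomorphic near the segment $[0,N-1]$, and
(\ref{sigma}) becomes
\begin{equation}\label{y}
(y-j)\Phi_j'+\Big(L_j+1-\frac1{\sigma(y)}\Big)\Phi_j=-\frac12\Phi_{j+1},
\qquad\Phi_{N+1}=0,\quad\Phi_N(0)=1 .
\end{equation}

\emph{Continuation in $\nu$.} Let
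$\Omega=\bC\setminus[n^{-2}(N-1)^{-1},\infty)$, with $\Omega=\bC$ if $N=1$.
This domain contains the given $\nu$ and the negative axis. For
$\nu\in\Omega$ the principal root $\sigma(y)$ is holomorphic and nonzero in
a convex neighbourhood of $[0,N-1]$, locally uniformly in $\nu$. We solve
(\ref{y}) in such a neighbourhood. First,
\begin{equation}\label{top}
\Phi_N(y)=\exp\int_0^y\frac{L_N+1-1/\sigma(\eta)}{N-\eta}\,d\eta .
\end{equation}
For $1\le j<N$ define
\[
c_j=L_j+1-\frac1{\sigma(j)},\qquad
I_j(y)=\exp\int_j^y\frac{1/\sigma(j)-1/\sigma(\eta)}{\eta-j}\,d\eta .
\]
Then (\ref{y}) reads
$((y-j)\partial_y+c_j)(I_j\Phi_j)=-\frac12I_j\Phi_{j+1}$. If
$c_j\notin\{0,-1,-2,\dots\}$ it has exactly one solution holomorphic at
$y=j$. For $\re c_j>0$ this solution is
\begin{equation}\label{step}
(I_j\Phi_j)(y)=-\frac12\int_0^1s^{c_j-1}
(I_j\Phi_{j+1})\big(j+s(y-j)\big)\,ds .
\end{equation}
For the other admissible $c_j$ it is the analytic continuation of this
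integral, obtained by subtracting a Taylor polynomial in $s$ and
integrating the latter explicitly.

Each $c_j$ is a nonconstant holomorphic function of $\nu$. So the excluded
values of $\nu$, together with $\nu=0$, form a closed discrete subset of
$\Omega$. On its complement, which is connected,
\[
a_{n,\ell,N}(\nu)=\big(q(2\sigma\nu^{-1}\partial_y)\Phi_1\big)(0)
\]
is holomorphic. The given $\nu$ is not excluded, since otherwise some $E_j$
with $1\le j<N$ would be an eigenvalue of $H_C$. By uniqueness and
(\ref{vanish}), it is a zero of $a_{n,\ell,N}$.

It remains to see that $a_{n,\ell,N}$ is not identically zero. Let
$\nu\to-\infty$. On $[0,N-1]$ we have $0<1/\sigma\le n$, and $1/\sigma\to0$
in $C^1$ on compact subsets of $(0,\infty)$. By dominated convergence
$I_j\to1$ and $\Phi_N\to(1-y/N)^{-L_N-1}$, uniformly on $[0,N-1]$.
Moreover $c_j\to L_j+1>0$. By (\ref{step}) and downward induction, each
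$\Phi_j$ converges uniformly on $[0,N-1]$ to a function $\Phi_j^\infty$
with
\[
(-1)^{N-j}\Phi_j^\infty>0 .
\]
Now solve (\ref{sigma}) for $\Psi_j'$. The coefficients of the resulting
linear system, and all their $\sigma$ derivatives, are $O(1/|\nu|)$ at
$\sigma=1/n$. Hence each derivative of $\Psi_1$ of positive order tends to
zero at that point. We conclude that
$a_{n,\ell,N}(\nu)\to q(0)\Phi_1^\infty(0)\ne0$. The lemma holds with
$\cZ_{n,N}$ the union over $\ell<n$ of the zero sets of $a_{n,\ell,N}$.
\eop

We return to the proof of the theorem. Let $\cN$ consist of the rational
numbers in $(0,1)$ and of all $\epsilon\in(0,1)$ such that
\[
\frac d{n^2|\epsilon+k|}\in\cZ_{n,N}
\quad\hbox{for some integers }d,n,N\ge1,\ k<0 .
\]
This set is countable. Let $\epsilon\notin\cN$ and suppose that
$\cB_\epsilon$ is uncountable.

By Theorem \ref{scaling}(iii) and the local Puiseux description of
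eigenvalues, $\cB_\epsilon$ is covered by countably many points and
countably many graphs $Z=1/\mu(\alpha)$. Here $\mu$ is a complex valued
analytic eigenvalue of $M(\epsilon,\alpha)$ on an interval. One of these
functions is real and positive at uncountably many points. It is then real
on its whole interval and positive on a subinterval. So a branch exists,
and by Lemma \ref{global} it extends to $\alpha=0$. Put $Z_0=Z(0)$.

Choose eigenvectors $\psi^\alpha$ at $(\alpha,Z(\alpha))$ with
$\|\psi^\alpha\|_*=1$, and expand
\[
\psi^\alpha=\sum_k\psi^\alpha_ke^{-ikt},\qquad A=\sum_kA_ke^{-ikt}.
\]
With $h_Z=p^2-Z/r$, the eigenvalue equation is
\begin{equation}\label{modes}
(h_{Z(\alpha)}-\epsilon-k)\psi^\alpha_k
=-\alpha\,(A\cdot p\,\psi^\alpha)_k .
\end{equation}
Along a sequence of nonzero $\alpha\to0$ the vectors $\psi^\alpha$ converge
in $\cD$ to an eigenvector of $K(0,Z_0)$. The eigenvalues of $h_{Z_0}$ are
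$-Z_0^2/4n^2$, and their ratios are rational. Since $\epsilon$ is
irrational, $\epsilon+k$ is one of them for exactly one integer $k=k_0$.
The limit is therefore $u_0e^{-ik_0t}$, where
\[
u_0\ne0,\qquad h_{Z_0}u_0=Eu_0,\qquad E=\epsilon+k_0=-\frac{Z_0^2}{4n^2}.
\]

If $A$ is a trigonometric polynomial, let $d\ge1$ be its degree and let $N$
be the least integer with $E+Nd>0$. Otherwise choose $d>|E|$ with
$A_d\neq0$ and put $N=1$. In both cases $A_d\ne0$ and
$E+(N-1)d<0<E+Nd$. Let $Q_j$ be the projection on the modes
$k>k_0+(j-1)d$. We claim that
\begin{equation}\label{orders}
\|Q_j\psi^\alpha\|_*\le C|\alpha|^j\qquad(1\le j\le N).
\end{equation}

Let $\theta=\pm i\pi/8$. The Fredholm operator $K_\theta(0,Z_0)-\epsilon$
commutes with the $Q_j$. By Theorem \ref{scaling}(iii) its kernel lies in
the mode $k_0$. As a map from $\cD$ to $\cK$ it is thus bounded below on
$Q_1\cD$. The same holds for $K_\theta(0,Z)-\epsilon$, uniformly for $Z$
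near $Z_0$. The dilated eigenvalue equation then gives
\[
\|Q_jS_\theta\psi^\alpha\|_\cD
\le C|\alpha|\,\|Q_j\,A\cdot p\,S_\theta\psi^\alpha\| .
\]
This proves (\ref{orders}) for $j=1$. If $j\ge2$ then $A$ has degree $d$,
so $Q_jA\cdot p=Q_jA\cdot p\,Q_{j-1}$, and (\ref{orders}) follows by
induction.

By (\ref{orders}) and Theorem \ref{scaling}(iv), the functions
$(-\alpha)^{-j}\psi^\alpha_{k_0+jd}$ are bounded in $H^2$. Along a
subsequence they converge weakly in $H^2$ to limits $u_j$, $1\le j\le N$.
We divide (\ref{modes}) with $k=k_0+jd$ by $(-\alpha)^j$ and pass to the
limit. For $j=1$ we use $\psi^\alpha\to u_0e^{-ik_0t}$. For $j\ge2$ we use
\[
(A\cdot p\,\psi^\alpha)_{k_0+jd}
=A_d\cdot p\,\psi^\alpha_{k_0+(j-1)d}+O(|\alpha|^j),
\]
which holds because all the other modes involved lie in the range of $Q_j$.
The result is
\[
(h_{Z_0}-E-jd)u_j=A_d\cdot p\,u_{j-1}\qquad(1\le j\le N).
\]
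A dilation turns $h_{Z_0}$ into $(Z_0^2/4)H_C$ and this system into
(\ref{uchain}), with $e$ a nonzero multiple of $A_d$ and
\[
\nu=\frac{4d}{Z_0^2}=\frac d{n^2|\epsilon+k_0|}\notin\cZ_{n,N}.
\]
The intermediate energies are not eigenvalues, by the uniqueness of $k_0$.
Lemma \ref{chain} gives $u_0=0$. This contradiction proves (i).

For (ii), note that $1-ZM(\epsilon,\alpha)$ is a holomorphic family of
Fredholm operators of index zero. Locally it fails to be invertible exactly
on the zero set of a holomorphic function, namely a finite determinant. So
$\cB$ is a real analytic set. By the structure theorem of {\L}ojasiewicz
\cite{KP}, such a set is a countable union of connected real analytic
submanifolds.

Suppose that one of them has dimension at least two. If $\epsilon$ is not
constant on it, then $\epsilon$ is a submersion on an open part of it. In
that case $\cB_\epsilon$ is uncountable for an interval of values
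$\epsilon$, which contradicts (i). If $\epsilon$ is constant, then some
level set of $\alpha$ in the submanifold is uncountable. In that case a
compact operator $M(\epsilon,\alpha)$ has uncountably many eigenvalues,
which is impossible.
\eop

\section{Instability at the thresholds}\label{threshold}

Complex scaling gives no information at integer quasi-energies. Here we use
the positivity of $1/r$ instead, together with local smoothing of the
familiar kind \cite{YK,Ya3}.

\begin{theorem}\label{thresholdthm}
\begin{enumerate}
\item[(i)] Let $R>0$, and let $w=r^{-1/2}$ for $r<R$ and $w=0$ otherwise.
The map $\Gamma f=wU(\cdot,0)f$ is compact from $L^2(\bR^3)$ to
$L^2((0,2\pi);L^2(\bR^3))=\cK$.
\item[(ii)] The set of $(\alpha,Z)$ for which $0$ is an eigenvalue of
$K(\alpha,Z)$ is a Borel set. For each $\alpha\in\bR$ it contains only
countably many $Z$.
\end{enumerate}
\end{theorem}

{\bf Proof.} (i) The propagator $U_0(t,s)$ for $Z=0$ is $e^{-i(t-s)p^2}$
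followed by a translation. Its kernel has modulus $(4\pi|t-s|)^{-3/2}$, and
its norm from $L^{4/3}$ to $L^4$ is at most $C|t-s|^{-3/4}$. Since
$w\in L^4$,
\[
\|wU_0(t,s)w\|\le C|t-s|^{-3/4}.
\]
Consider the integral operator in $\cK$ with kernel $wU_0(t,s)w$. Removing
the region $|t-s|<\delta$ changes it by $O(\delta^{1/4})$ in norm and,
since $w\in L^2$, leaves a Hilbert--Schmidt operator. So it is compact. For
every $s$ it equals $\Gamma_s\Gamma_s^*$, where
$\Gamma_sf=wU_0(\cdot,s)f$. Hence the $\Gamma_s$ are compact and uniformly
bounded.

Write $r^{-1}=w^2+b$ with $b$ bounded. For $f\in H^2$, Duhamel's formula
gives
\[
(1-iZV)\Gamma f=\Gamma_0f
+iZ\int_0^{2\pi}1_{\{t>s\}}\Gamma_s\,b\,U(s,0)f\,ds ,
\]
where $V$ has the kernel $1_{\{t>s\}}wU_0(t,s)w$. This is a Volterra kernel
with an integrable singularity, so $1-iZV$ is invertible. By dominated
convergence the right side maps weakly null sequences to null sequences.
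Thus $\Gamma$ is bounded and compact.

(ii) Since $\cD$ is a common core, the resolvent of $K$ is strongly
continuous in $(\alpha,Z)$. The projection $\Pi$ on $\ker K$ satisfies
$\|\Pi f\|=\inf_{\delta>0}\delta\|(K-i\delta)^{-1}f\|$, which is upper
semicontinuous in $(\alpha,Z)$. Letting $f$ run through a countable dense
set shows that our set is Borel.

Fix $\alpha$, and let $U,U'$ be the propagators for two charges $Z\ne Z'$.
For $f,f'\in H^2$,
\begin{multline*}
\langle U'(2\pi,0)f',U(2\pi,0)f\rangle-\langle f',f\rangle\\
=i(Z-Z')\int_0^{2\pi}
\langle r^{-1/2}U'(t,0)f',r^{-1/2}U(t,0)f\rangle\,dt .
\end{multline*}
By (i) this identity extends to all $f,f'\in L^2$. Now $0$ is an eigenvalue
of $K(\alpha,Z)$ exactly if $U(2\pi,0)$ has a fixed vector $f_Z\ne0$. For
two fixed vectors the left side vanishes. So the nonzero vectors
$r^{-1/2}U(\cdot,0)f_Z$ belonging to different $Z$ are orthogonal in the
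separable space $\cK$.
\eop

Combining the two sections we obtain complete ionization.

\begin{corollary}\label{ionization}
Let $\cE:\bR\to\bR^3$ be continuous, $2\pi$ periodic, of zero mean and not
identically zero, and let $\cU(t)$ be the evolution generated by (\ref{H}).
For all $(\lambda,\omega)\in\bR\times(0,\infty)$ outside a set of Lebesgue
measure zero, and with $T=2\pi/\omega$:
\begin{enumerate}
\item[(i)] the Floquet operator $\cU(T)$ has purely absolutely continuous
spectrum;
\item[(ii)] for all $\varphi,\psi\in L^2(\bR^3)$ and $R>0$,
\[
\lim_{|t|\to\infty}\langle\varphi,\cU(t)\psi\rangle=0,\qquad
\lim_{|t|\to\infty}\int_t^{t+T}\!\!\int_{|x|<R}
|(\cU(s)\psi)(x)|^2\,dx\,ds=0 .
\]
\end{enumerate}
Moreover, for all but countably many $\alpha\in\bR$ the curve
$\lambda=\alpha\omega^{3/2}$ contains only countably many exceptional
points.
\end{corollary}

{\bf Proof.} Call $(\alpha,Z)$ exceptional if $K(\alpha,Z)$ has an
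eigenvalue. Such a point belongs either to the projection of $\cB$ or to
the set of Theorem \ref{thresholdthm}(ii). The first set is null by Theorem
\ref{curves}(ii), and the second by Fubini's theorem. On a connected
analytic curve in $\cB$ the coordinate $\alpha$ is either constant or takes
each value countably often. Together with Theorem \ref{thresholdthm}(ii)
this gives the last assertion.

At a point which is not exceptional, $K$ has purely absolutely continuous
spectrum by Theorem \ref{scaling}(iii). The same then holds for $U(2\pi,0)$
and for $\cU(T)$, which is (i).

By the Riemann--Lebesgue lemma, $\cU(T)^k\psi$ tends weakly to zero as
$|k|\to\infty$. We have $\cU(kT+s)=\cU(s)\cU(T)^k$, and the set
$\{\cU(s)^*\varphi;\ 0\le s\le T\}$ is compact. This gives the first limit
in (ii). The gauge factor does not change the position density, so the
second limit may be checked for $U$. Since $w^2\ge1/R$ on $\{r<R\}$,
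\[
\int_{2\pi k}^{2\pi(k+1)}\!\!\int_{|x|<R}|U(s,0)\psi|^2\,dx\,ds
\le R\,\|\Gamma U(2\pi,0)^k\psi\|^2 .
\]
The right side tends to zero because $\Gamma$ is compact.
\eop

\end{document}
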